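\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
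\def\F{\mathbb F}
\def\P{\mathbb P}
\def\DD{\mathbb D}
\def\DC{\mathcal D}
\def\FC{\mathcal F}
\def\GC{\mathcal G}
\def\HC{\mathcal H}
\def\LC{\mathcal L}
\def\MC{\mathcal M}
\def\OC{\mathcal O}

\title{Intersection cohomology of the Drinfeld tower\\ and of $p$-adic period domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the $\ell$-adic intersection cohomology of projective space with coefficients in any local system of the Drinfeld tower. It is pure, and it is the tensor product of a Speh representation with the dual of its Arthur parameter. We prove the corresponding formula for the period domains of all basic local Shimura varieties of inner forms of $\GL_n$. It is a local analogue, for discrete Arthur parameters, of the Arthur--Kottwitz description of the intersection cohomology of Shimura varieties. The proof shows that the intersection complexes of Speh representations on the stack of vector bundles on the Fargues--Fontaine curve satisfy the Hecke eigenvalue equations, and it determines all their stalks.
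\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, with Weil group $W$, let $C=\widehat{\overline K}$, and let $n\ge2$. Drinfeld's space $\Omega$ is what remains of $\P^{n-1}_K$ once all the $K$-rational hyperplanes are removed. It carries an action of $G=\GL_n(K)$. Let $D$ be the division algebra of invariant $1/n$ over $K$. The coverings constructed in \cite{Dr} attach to each irreducible smooth $\overline\Q_\ell$-representation $\tau$ of $D^*$ a $G$-equivariant local system $\LC_\tau$ on $\Omega_C$. Here $\ell\neq p$.

Suppose that the Jacquet--Langlands transfer of $\tau$ is supercuspidal. Then the cohomology of $\LC_\tau$ lies in the middle degree and realizes the Langlands and Jacquet--Langlands correspondences \cite{Har,HT}. On the first covering this is the case of primitive characters, treated by local methods by Wang \cite{Wa} and, in de Rham cohomology, by Junger \cite{Jun}. See \cite{CDN,DN} for the de Rham cohomology of the higher coverings. For the other $\tau$, the $\ell$-adic cohomology with compact support is known from the work of Boyer and Dat \cite{Boy,Dat1}, and it is much less regular. It is not pure, and each degree carries a different representation of $G$, in general not unitary.

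Our guide is the analogy with non-compact Shimura varieties. There, such irregularities disappear in the intersection cohomology of the minimal compactification, which is described, following Zucker, Arthur and Kottwitz, by discrete Arthur parameters. Now $\Omega$ has a compactification, namely $\P^{n-1}$, whose boundary strata are profinite families of smaller Drinfeld spaces. One can therefore form the middle extension of $\LC_\tau$ and its cohomology $\IH^*(\P^{n-1}_C,\LC_\tau)$ (see \S\ref{ss:period}). The answer involves the following objects:
\begin{itemize}
\item the factorization $n=sg$ and the supercuspidal representation $\pi$ of $\GL_g(K)$ such that $\tau$ corresponds to the generalized Steinberg representation $\St_s(\pi)$;
\item the Speh representation $\Sp_s(\pi)$ of $G$, which is the Zelevinsky dual of $\St_s(\pi)$;
\item the Langlands parameter $\sigma$ of $\pi$, and its twists $\sigma_j=\sigma(\frac{s+1}2-j)$ for $1\le j\le s$.
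\end{itemize}

\begin{theointro}\label{thA}
For every $\tau$ there are isomorphisms of $G\times W$-representations
\[
\IH^m(\P^{n-1}_C,\LC_\tau)\cong
\begin{cases}
\Sp_s(\pi)\otimes\sigma^\vee(-m/2)&\text{if } m=n-s,\ n-s+2,\ \dots,\ n+s-2,\\
0&\text{otherwise.}
\end{cases}
\]
\end{theointro}

The same holds for the other period domains. Let $E_d$ be the semistable bundle of rank $n$ and degree $d$ on the Fargues--Fontaine curve. Its automorphism group $G_d$ is an inner form of $G$. Let $\Sp_d$ be the Zelevinsky dual of the transfer of $\St_s(\pi)$ to $G_d$. Thus $\Sp_0$ is the Speh representation above and $\Sp_1=\tau$.

For $0<a<n$, let $\Gr$ be the Grassmannian, of dimension $N=a(n-a)$, of the subsheaves $E'\subset E_d$ whose quotient is a $C$-vector space of dimension $a$. The period domain is the open subset where $E'\cong E_{d-a}$. The basic local Shimura variety of infinite level is a $G_{d-a}$-torsor over it, so $\Sp_{d-a}$ defines a sheaf $\LC$ on the period domain.

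\begin{theointro}\label{thB}
For all $d$, $a$ and $i$ there is an isomorphism of $G_d\times W$-representations
\[
\IH^{N+i}(\Gr_C,\LC)(N/2)\cong\Sp_d\otimes\bigoplus_\lambda\ \bigotimes_{j=1}^s\wedge^{\lambda_j}\sigma_j ,
\]
where $\lambda\in\Z_{\ge0}^s$ satisfies $\sum_j\lambda_j=a$ and $\sum_j(2j-s-1)\lambda_j=i$.
\end{theointro}

The second factor is the part of weight $i$, for Arthur's $\mathrm{SL}_2$, of $\wedge^a(\sigma\boxtimes\mathrm{Sym}^{s-1})$. So the formula of the Kottwitz conjecture holds degree by degree for every discrete Arthur parameter of $\GL_n$, provided that one uses intersection cohomology.

The usual tools for computing intersection cohomology are missing here. The boundary has infinitely many components, the monodromy around it is in general wild, and no purity or decomposition theorem is available. We work instead on the stack $\Bun_n$ of vector bundles on the curve, with the Hecke operators $T_V$ of Fargues and Scholze \cite{FS}. Put $\phi=\bigoplus_j\sigma_j$. For an algebraic representation $V$ of $\GL_n$, let $V_i$ be the part of weight $i$ of $V\circ\phi$, where $\sigma_j$ is given the weight $2j-s-1$.

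\begin{theointro}\label{thC}
Let $\FC$ be the sheaf on $\Bun_n$ whose component of degree $d$ is the intersection complex $\IC(\Sp_d)$.
\begin{enumerate}
\item Let $E$ be a bundle whose stratum has codimension $c$. The stalk $\FC_E$ is zero unless the ranks of all the Harder--Narasimhan pieces of $E$ are divisible by $g$. In that case it is an irreducible representation, given by \eqref{eq:final}, placed in degree $c-c/g$.
\item For every $V$ one has $T_V\FC\cong\bigoplus_i\FC\otimes V_i[-i]$, and $W$ acts on the $i$-th perverse cohomology sheaf through its action on $V_i$.
\end{enumerate}
\end{theointro}

Near $\phi$, the standard Hecke operator splits into commuting equivalences $T_1,\dots,T_s$. We construct a sheaf which is periodic under the $T_{j+1}T_j^{-1}$, as a colimit of translates of $\Sp_0$. Periodicity moves any of its constant terms to degree zero, where it is controlled by a Jacquet module. This gives the stalks on the unstable strata, by induction on $s$. The stalks on the semistable strata are then known up to a shift, which we remove by Artin vanishing and duality.

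Some cases were known. For $s=1$ the boundary contributes nothing, and the theorems follow from \cite{HT,HKW,Han1,ALB}. For $g=1$ the sheaf $\FC$ has rank one, and one recovers the cohomology of Grassmannians. The Lubin--Tate period domain has no boundary, and that case is due to Dat \cite{Dat1,Dat2}, who pointed out the relation with Arthur's formalism. The closest precedent for Theorem \ref{thC}(1) is Boyer's computation \cite{Boy} of the middle extensions of Harris--Taylor local systems on special fibres of Shimura varieties, where the closure relations are the opposite ones. Graded Hecke eigenvalues for Arthur parameters appear in \cite{FLN,BZSV}, and Koshikawa and Shin have proposed such eigensheaves in the present setting. The splitting of Hecke operators by the spectral action is used in \cite{Ngu,Han2}. To our knowledge the three theorems are new when $g,s>1$, apart from the Lubin--Tate case.

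We do not use the categorical local Langlands conjecture. From Boyer's theorem we use only the degrees in which the Galois representations occur. The results are $\ell$-adic, and we do not prove a de Rham version. We also do not claim higher compatibilities between the isomorphisms of Theorem \ref{thC}(2).

\section{Preliminaries}

\subsection{General conventions}

Let $\varpi$ be a uniformizer of $K$ and $k$ an algebraic closure of its residue field $\F_q$. Put $\Lambda=\overline\Q_\ell$ and fix $\sqrt q\in\Lambda$. The correspondence $\rec$ is normalized as in \cite{HT}, so that $\rec(|\cdot|)=\Lambda(1)$. Parabolic induction, written $\times$, and Jacquet modules are normalized and taken with respect to upper triangular parabolic subgroups.

We fix $\pi$ and $s$, with $n=sg\geq1$, and put $\pi_j=\pi|\det|^{\frac{s+1}2-j}$. Thus $\rec(\pi_j)=\sigma_j$. Everything we prove for $(\pi_1,\dots,\pi_s)$ applies to $(\pi_j)_{j\in J}$ for any interval $J\subset[1,s]$, and to the contragredient family.

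Let $(e_j)$ be the canonical basis of $\Z^s$. For $\lambda\in\Z^s$ put
\[
\deg\lambda=\sum_j\lambda_j,\qquad |\lambda|=\sum_j(2j-s-1)\lambda_j,\qquad p_j(\lambda)=\lambda_{j+1}+\dots+\lambda_s .
\]
For $1\le j<s$ put $\alpha_j=e_{j+1}-e_j$. Then $|\alpha_j|=2$ and $p_i(\alpha_j)=\delta_{ij}$.

\subsection{Representations}\label{ss:rep}

By \cite[\S2]{Zel}, the irreducible representations of $G$ with cuspidal support $\{\pi_1,\dots,\pi_s\}$ correspond to the orientations of the path $1-2-\dots-s$. The Jacquet module to $\GL_g(K)^s$ of such a representation is the sum of the $\pi_{w(1)}\otimes\dots\otimes\pi_{w(s)}$, over the orderings $w$ in which every arrow points from an earlier vertex to a later one.

Let $v_m$ be the representation for which all arrows point towards $m$. It is the only one all of whose orderings end with $m$. We have $v_1=\Sp_0$ and $v_s=\St_s(\pi)$. We write $\Sp(J)$ and $\St(J)$ for their analogues for an interval $J$. The geometric lemma and Frobenius reciprocity give exact sequences
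\begin{align}
0\to v_j\to{}& \Sp([j+1,s])\times\St([1,j])\to v_{j+1}\to0,\label{eq:ext1}\\
0\to v_{j+1}\to{}& \St([1,j])\times\Sp([j+1,s])\to v_j\to0.\label{eq:ext2}
\end{align}

For an interval $J$ we define $\Sp_d(J)$ in the same way as $\Sp_d$. Put $e=\gcd(s,d)$. We use two standard facts about $G_d$.
\begin{enumerate}
\item[(R1)] An irreducible representation of $G_d$ whose parameter has semisimplification $\phi$ has the same cuspidal support as $\Sp_d$, and this support has $e$ terms. Cut $[1,s]$ into intervals $J_1>\dots>J_e$ of length $s/e$. Then $\Sp_d$ is the only irreducible representation whose Jacquet module to the corresponding Levi subgroup is $\boxtimes_a\Sp_{d/e}(J_a)$. See \cite{DKV,Bad}.
\item[(R2)] In the category of smooth representations on which $\varpi$ acts by the same scalar, $\Sp_d$ has projective dimension at most $e-1$. Indeed, its block is the module category of an affine Hecke algebra of type $\GL_e$ \cite{SS,OS}.
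\end{enumerate}

\begin{lem}\label{lem:brick}
Let $Y\ne0$ be a complex of representations whose total cohomology has finite length, with all constituents isomorphic to $v$. If $\End(Y)=\Lambda$ and $\Hom(Y,Y[i])=0$ for $i<0$, then $Y$ is a shift of $v$.
\end{lem}

\begin{proof}
Let $a\le b$ be the extreme degrees of the cohomology. A composite $H^b(Y)\twoheadrightarrow v\hookrightarrow H^a(Y)$ defines a non-zero map $Y\to Y[a-b]$. Hence $a=b$, and the composite is an isomorphism.
\end{proof}

\subsection{Sheaves on the stack of vector bundles}

We use the six operations with coefficients in $\Lambda$ deduced from \cite{Sch}. For $M$ a product of general linear groups, the resulting category $\DC(\Bun_M)$ is the category $D_{\rm lis}(\Bun_M,\Lambda)$ of \cite{FS}. We recall some facts from \cite[Ch.~III, V, VII]{FS}.

The connected components $\Bun_M^{\mathbf d}$ are indexed by the degrees of the factors. Each has a unique semistable point, which is open. If a bundle $E$ has Harder--Narasimhan pieces of ranks $n_a$ and degrees $d_a$, listed by decreasing slope, its stratum has codimension
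\[
c(E)=\sum_{a<b}(d_an_b-d_bn_a).
\]
For $M$-bundles one sums over the factors. The stalk $\GC_E$ of a sheaf is a complex of smooth representations of the product of the automorphism groups of the pieces. A sheaf is zero if all its stalks are. We write $i_!\xi$ for the extension by zero of a representation $\xi$ from a semistable point.

Call $\GC$ \emph{admissible} if the invariants of each stalk under each open pro-$p$ subgroup form a perfect complex. These are the universally locally acyclic sheaves, and Verdier duality $\DD$ is an involution on them. If $\xi$ is irreducible, then $i_!\xi$ is compact and admissible. Conversely, if $i_!Y$ is compact and admissible, the total cohomology of $Y$ has finite length.

The intersection complex $\IC(\xi)$ of an irreducible $\xi$ is its middle extension from the semistable point. We use the usual characterization: an admissible sheaf $\GC$ on a component is isomorphic to $\IC(\xi)$ if its semistable stalk is $\xi$ and if, for every unstable $E$,
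\begin{equation}\label{eq:IC}
\GC_E\text{ and }(\DD\GC)_E\text{ lie in degrees}<c(E).
\end{equation}

\subsection{Hecke operators}\label{ss:hecke}

Let $T$ be the Hecke operator that raises the degree by one. Its stalks are
\[
(T\GC)_E=R\Gamma(\{E'\subset E\},\GC)[n-1](\tfrac{n-1}2),
\]
where $E'$ runs over the projective space of subsheaves of colength one at the point given by $C$. Let $T^\vee$ be the operator defined by the transposed correspondence. Both carry an action of $W$.

We normalize the operators $T_V$ so that $T$ and $T^\vee$ belong to the standard representation and its dual. They commute with colimits and preserve compact and admissible objects \cite[IX.2]{FS}. The semisimple parameter that \cite{FS} attaches to an irreducible representation of $G_d$ is the one given by the Langlands and Jacquet--Langlands correspondences \cite[IX.7.4]{FS}, \cite[Th.~6.6.1]{HKW}.

The ring of functions on the stack of $L$-parameters acts on $\DC(\Bun_n)$. Let $\mathfrak m$ be the maximal ideal defined by $\phi$, and let $\DC_\phi$ be the full subcategory of sheaves which become zero on inverting any element of $\mathfrak m$. By the spectral action \cite[X.1.1]{FS}, vector bundles on the stack of parameters act on $\DC(\Bun_n)$, and the universal representation acts by $T$. On $\DC_\phi$, this action extends to the base change of the stack to any \'etale neighbourhood of $\mathfrak m$.

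On a small such neighbourhood, the universal Weil--Deligne representation has the form
\begin{equation}\label{eq:univ}
\bigoplus_j\sigma_j\otimes\mathrm{unr}(x_j)\otimes L_j .
\end{equation}
Here $L_j$ is a line bundle, $x_j$ is a function equal to $1$ at $\mathfrak m$, and the monodromy sends the summand $j+1$ to the summand $j$. Indeed, a suitable power of Frobenius commutes with the Weil group and acts on the $\sigma_j$ by distinct scalars. Its generalized eigenspaces are deformations of the $\sigma_j$ with constant restriction to inertia, hence unramified twists.

Let $T_j$ be the action of $L_j$, and put $T^\lambda=\prod_jT_j^{\lambda_j}$. These are commuting autoequivalences of $\DC_\phi$, and $T^\lambda$ raises the degree by $\deg\lambda$. We have
\begin{equation}\label{eq:TV}
T_V\cong\bigoplus_\lambda T^\lambda\otimes V_\lambda ,
\end{equation}
where $V_\lambda$ is the weight space for the centralizer $\mathbb G_m^s$ of $\phi$. In particular $T^{(g,\dots,g)}$ is the translation by $\OC(1)$.

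The $T_j$ can be recovered from the action of $W$. Choose $\varepsilon_j\in\Lambda[W]$ acting as a projector of rank one on $\sigma_j$ and as zero on the other $\sigma_i$. Since $W$ acts on \eqref{eq:univ} by block triangular matrices, the summand on which $\varepsilon_j$ is invertible near $\mathfrak m$ is isomorphic to $L_j$. On the complementary summand, $\varepsilon_j$ is nilpotent modulo $\mathfrak m$. Hence
\begin{equation}\label{eq:loc}
T_j\GC\cong(T\GC)[\varepsilon_j^{-1}]\qquad(\GC\in\DC_\phi),
\end{equation}
and $T_j^{-1}$ is obtained from $T^\vee$ in the same way.

Duality sends the admissible objects of $\DC_\phi$ to $\DC_{\phi^\vee}$ \cite[IX.5]{FS}. It commutes with $T$, whose correspondence is proper and smooth, and it dualizes the action of $W$. Therefore, for admissible $\GC$,
\begin{equation}\label{eq:dual}
\DD\,T^\lambda\GC\cong T^{\lambda^*}\DD\GC,\qquad\text{where }\lambda^*_j=\lambda_{s+1-j},\quad|\lambda^*|=-|\lambda| .
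\end{equation}

\section{The geometry of period domains}

\subsection{Period domains and their intersection cohomology}\label{ss:period}

Let $\Gr$ be a Grassmannian of minuscule modifications $E'$ of $E_d$, with either $E'\subset E_d$ or $E'\supset E_d$. Let $\beta:\Gr_C\to\Bun_n$ be the map given by $E'$. The inverse images of the strata are the Newton strata, and the open one is the period domain. A representation $\xi$ of the automorphism group of the semistable $E'$ gives a sheaf $\LC_\xi$ on the period domain. We put
\[
\IH^*(\Gr_C,\LC_\xi)=H^*(\Gr_C,\beta^*\IC(\xi)).
\]
The map $[\Gr_C/G_d]\to\Bun_n\times\operatorname{Spd}C$ is cohomologically smooth, since its source is open in a Hecke stack. So $\beta^*\IC(\xi)$ is the middle extension of $\LC_\xi$ along the Newton strata.

\subsection{The Drinfeld tower}

The modifications $E'\supset\OC^n$ of colength one form $\P^{n-1}$. Suppose that the smallest $K$-rational subspace containing a given line has dimension $h$. Then the corresponding $E'$ is $\OC(1/h)\oplus\OC^{n-h}$. Thus the period domain is $\Omega$, and the stratum of index $h$ is a profinite family of Drinfeld spaces of dimension $h-1$. The $D^*$-torsor over $\Omega$ is the Drinfeld tower. In particular,
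\begin{equation}\label{eq:Dr}
(T^\vee i_!\tau)_{E_0}=R\Gamma_c(\Omega_C,\LC_\tau)[n-1](\tfrac{n-1}2).
\end{equation}
We need the following part of Boyer's theorem. It is carried over to the Drinfeld tower by the Faltings--Fargues isomorphism.

\begin{theo}[{\cite{Boy}, \cite[\S4.1]{Dat1}}]\label{th:boyer}
There is an irreducible representation $\sigma'$ of $W$ with the following property. The group $H_c^{n-1+i}(\Omega_C,\LC_\tau)$ is non-zero exactly for $0\le i<s$, and it is then $\sigma'(-i)$-isotypic.
\end{theo}

\subsection{A vanishing lemma}

\begin{lem}\label{lem:artin}
Let $\xi$ be a smooth representation of $G_{d-1}$ on which $\varpi$ acts by a scalar. Suppose that $\xi$ has projective dimension at most $m$ among such representations. Then $(Ti_!\xi)_{E_d}$ lies in degrees $\ge-m$.
\end{lem}

\begin{proof}
Let $\MC_H$ be the local Shimura variety of modifications $E_{d-1}\subset E_d$, at an open pro-$p$ level $H\subset G_{d-1}$. It is smooth of dimension $n-1$. We first show that
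\begin{equation}\label{eq:artin}
H^i_c(\MC_{H,C},\Lambda)=0\qquad\text{for }i<n-1 .
\end{equation}

The bundle $\mathcal Hom(E_{d-1},E_d)$ is isomorphic to $\OC(1/n)^n$. By \cite[II.2]{FS}, its space of sections is $\operatorname{Spd}k[[y_1^{1/p^\infty},\dots,y_n^{1/p^\infty}]]$. The determinant maps it to the space $\operatorname{Spd}k[[t^{1/p^\infty}]]$ of sections of $\OC(1)$, and is given by a perfect power series $\Delta$. The geometric fibre over $t\ne0$ is the part of the infinite level tower on which the determinant is fixed.

The locus $\Delta\ne0$ is exhausted by the quasi-compact open subsets
\[
U=\{|y_i|^b\le|\Delta|\neq0\text{ for all }i\},\qquad b\geq1 .
\]
The geometric fibre $\overline U$ of $U$ is the limit of quasi-compact open subsets $U_H\subset\MC_{H,C}$, along pro-$p$ Galois coverings. So $H^j(\overline U,\F_\ell)$ is the union of its finite Galois-stable direct summands $H^j(U_H,\F_\ell)$. Let $j$ be the top degree in which it is non-zero, and let $\mathbb L$ be a non-zero finite summand, viewed as a local system on $t\ne0$.

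Extend scalars to $C^\flat$ and restrict to an annulus $A=\{|t|=r\}$. The inverse image $U_A\subset U_{C^\flat}$ is a rational subset of a perfectoid closed polydisc. On approximating $\Delta$ by a polynomial in the $y_i^{1/p^\infty}$, we see that $U_A$ is the perfection of an affinoid of dimension $n$. The local systems on an affinoid have no cohomology above its dimension \cite[Th.~7.3]{BM}. Apply this first to $A$. Base change and the Leray spectral sequence then give surjections
\[
H^{j+1}(U_A,\mathbb L^\vee)\twoheadrightarrow H^1(A,\mathbb L\otimes\mathbb L^\vee)\twoheadrightarrow H^1(A,\F_\ell)\ne0 .
\]
Applying it to $U_A$, we get $j\le n-1$.

Hence the $U_H$ have no cohomology above degree $n-1$, with coefficients in $\F_\ell$ and therefore in $\Lambda$. They exhaust an open and closed part of $\MC_{H,C}$ whose translates under $G_d$ cover $\MC_{H,C}$. Poincar\'e duality now gives \eqref{eq:artin}.

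By \cite[IX.3]{FS}, the stalk at $E_d$ of $Ti_!(\text{c-ind}_H\Lambda)$ is $R\Gamma_c(\MC_{H,C},\Lambda)[n-1]$, up to a Tate twist. It therefore lies in degrees $\ge0$. The element $\varpi$ shifts the valuation of the determinant, so $\varpi-z$ is injective on this cohomology for any $z\in\Lambda^*$. The same bound thus holds for the representations $\text{c-ind}_H\Lambda/(\varpi-z)$. These are projective generators of the category in the statement, and the lemma follows.
\end{proof}

\section{Eisenstein series and constant terms}

Let $P\subset\GL_n$ be the standard parabolic subgroup with Levi quotient $M=\prod_{a=1}^r\GL_{n_a}$. The stack $\Bun_P$ classifies flags of subbundles $0=A_0\subset\dots\subset A_r=E$. It has projections $\mathfrak p$ to $\Bun_n$ and $\mathfrak q$ to $\Bun_M$. In degree $\mathbf d$ it is smooth of dimension $\dim_P=\sum_{a<b}(n_ad_b-n_bd_a)$. We view the character $\delta_P^{1/2}$ as a sheaf of rank one on $\Bun_M$, through the determinants. Following \cite{HI,HHS}, we put
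\[
\Eis\HC=\mathfrak p_!\mathfrak q^*(\HC\otimes\delta_P^{1/2})[\dim_P],\qquad
\CT\GC=\delta_P^{1/2}\otimes\mathfrak q_!\mathfrak p^*\GC[\dim_P].
\]

Extensions of semistable bundles of the same slope split. So, in degree zero, $\Eis(i_!\xi)$ is the extension by zero of the parabolic induction of $\xi$. Likewise, if $E$ is semistable and $\gr E$ is a decomposition of $E$ into subbundles, then $(\CT\GC)_{\gr E}$ is the Jacquet module of $\GC_E$.

Now let $\gr E$ be the Harder--Narasimhan graded of an unstable $E$. The fibre of $\mathfrak q$ at $\gr E$ is the classifying stack of a connected unipotent group of dimension $c(E)$. Hence, up to an unramified character,
\begin{equation}\label{eq:HN}
(\CT\GC)_{\gr E}\cong\GC_E[c(E)].
\end{equation}

\begin{lem}\label{lem:filt}
Let $T^{(a)}$ be the operator $T$ of the $a$-th factor of $M$. Then $T\circ\Eis$ has a $W$-equivariant filtration with graded pieces $\Eis\circ T^{(a)}$. Similarly, $\CT\circ T^\vee$ has one with graded pieces $T^{(a)\vee}\circ\CT$.
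\end{lem}

\begin{proof}
The functor $T\circ\Eis$ is computed on the stack of modifications $E'\subset E$ together with a flag $A'_\bullet$ of $E'$. Let $A_\bullet$ be the saturation of this flag in $E$. Stratify by the least $a$ such that $A_a\ne A'_a$. The stratum of index $a$ maps to the stack which computes $\Eis\circ T^{(a)}$, namely that of flags $A_\bullet$ together with a subsheaf of colength one in $A_a/A_{a-1}$.

Put $n^-=\sum_{b<a}n_b$ and $n^+=\sum_{b>a}n_b$. A fibre of this map consists of the hyperplanes in the fibre of $E$ that contain $A_{a-1}$ and induce a given hyperplane in $A_a/A_{a-1}$. It is an affine space of dimension $n^+$. Taking into account the normalizations of $T$ and $T^{(a)}$, we find a factor $[n^--n^+](\frac{n^--n^+}2)$. The shift is the change in $\dim_P$. The Tate twist is cancelled by $\delta_P^{1/2}$, whose $a$-th component is $|\det|^{(n^+-n^-)/2}$.

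We have obtained a filtration of the kernel of $T\circ\Eis$. Transposing the kernels gives the second assertion.
\end{proof}

Let $J=(J_1,\dots,J_r)$ be an ordered partition of $[1,s]$ into non-empty subsets. It defines the Levi subgroup $M_J=\prod_a\GL_{g|J_a|}$ and the parameter $\phi_J=(\bigoplus_{j\in J_a}\sigma_j)_a$. As in \S\ref{ss:hecke}, we get a subcategory $\DC_J\subset\DC(\Bun_{M_J})$ with equivalences $T^\lambda$. These raise the degree by $\deg_J\lambda=(\sum_{j\in J_a}\lambda_j)_a$. Let $\CT_J$ be the functor $\CT$ followed by local cohomology at the maximal ideal of $\phi_J$. It takes values in $\DC_J$.

\begin{coro}\label{cor:commute}
\begin{enumerate}
\item For $\GC\in\DC_\phi$ one has $\CT_JT^\lambda\GC\cong T^\lambda\CT_J\GC$.
\item If $\HC\in\DC_J$ and $\Eis\HC\in\DC_\phi$, then $T^\lambda\Eis\HC\cong\Eis T^\lambda\HC$.
\item Let $\GC\in\DC_\phi$. Let $\gr E$ be the Harder--Narasimhan graded of an unstable $E$, or a decomposition of a semistable $E$. Then $(\CT\GC)_{\gr E}=\bigoplus_J(\CT_J\GC)_{\gr E}$, where $J$ runs over the ordered partitions with $M_J=M$.
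\end{enumerate}
\end{coro}

\begin{proof}
For (2) with $\lambda=e_j$, invert $\varepsilon_j$ in Lemma \ref{lem:filt} and use \eqref{eq:loc}. Only the graded piece with $j\in J_a$ survives. The general case follows, since $\Eis$ commutes with translation by $\OC(1)$.

Local cohomology commutes with Hecke operators and with colimits. So the same argument proves (1) for $\lambda=-e_j$, and hence for all $\lambda$.

By \cite[IX.7.2, IX.7.3]{FS}, functions on the parameters for $\GL_n$ act on the stalk in (3) through their restriction to the parameters for $M$. The unramified twist in \cite[IX.7.2]{FS} is the one removed by the normalization of $\CT$. This follows from Lemma \ref{lem:filt} applied to a generic unramified twist of a representation; see also \cite{HI}. The parameters for $M$ above $\phi$ are the finitely many $\phi_J$, whence (3).
\end{proof}

The same statements hold, with the same proofs, for the constant term from $M_J$ to $M_{J'}$, where $J'$ is obtained by choosing an ordered partition of each $J_a$. We call such a $J'$ a \emph{refinement} of $J$.

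\section{The intersection complex of a Speh representation}

\subsection{Hecke translates}

For $\lambda\in\Z^s$ put
\[
X_\lambda=T^\lambda(i_!\Sp_0)[\,|\lambda|\,].
\]
This sheaf lives on the component of degree $\deg\lambda$, and it is compact and admissible. Like $\Sp_0$, it has only scalar endomorphisms and no negative self-extensions.

\begin{prop}\label{prop:vm}
One has $X_{e_1}\cong i_!\tau$, and $X_{e_1-e_m}\cong i_!v_m[1-m]$ for $1\le m\le s$.
\end{prop}

\begin{proof}
Every subsheaf of colength one of $\OC(1/n)$ is a trivial bundle. So $T_m^{-1}i_!\tau=i_!Y_m$ for a complex $Y_m$ of representations of $G$, whose total cohomology has finite length.

Let $J$ be a partition into singletons in which $m$ is not the last. A proper subbundle of $\OC(1/n)$ has degree $\le0$. Hence $\CT_J(i_!\tau)$ vanishes in degree $\deg_Je_m$. By Corollary \ref{cor:commute}(1), $\CT_J(i_!Y_m)$ vanishes in degree zero. So every ordering in the Jacquet module of $Y_m$ ends with $m$, and every constituent of $Y_m$ is $v_m$. As $T_m$ is an equivalence, Lemma \ref{lem:brick} shows that $Y_m$ is a shift of $v_m$.

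Now $T^\vee i_!\tau=\bigoplus_mi_!Y_m\otimes\sigma_m^\vee$, and $\sigma_m^\vee=\sigma_s^\vee(m-s)$. Comparing with \eqref{eq:Dr} and Theorem \ref{th:boyer}, we find $Y_m=v_m[m-s]$. Both formulas follow, since $|e_m|=2m-s-1$.
\end{proof}

\begin{lem}\label{lem:maps}
For every $\lambda$ and every $1\le j<s$, there are maps
\[
u_j:X_\lambda\to X_{\lambda+\alpha_j},\qquad u'_j:X_{\lambda+\alpha_j}\to X_\lambda[2]
\]
with the following properties.
\begin{enumerate}
\item The cone of $u_j$ is a shift of $\Eis T^{\lambda-e_1+e_{j+1}}i_!\bigl(\Sp([j+1,s])\boxtimes\St([1,j])\bigr)$.
\item The map $u_j$ is an isomorphism at $E$, unless $E$ has a subbundle of rank $(s-j)g$ and degree $p_j(\lambda)+1$.
\item The map $u'_j$ is an isomorphism at $E$, unless $E$ has a quotient bundle of that rank and degree.
\end{enumerate}
\end{lem}

\begin{proof}
For $\lambda=e_1-e_{j+1}$, use Proposition \ref{prop:vm} and take the boundary maps of \eqref{eq:ext1} and \eqref{eq:ext2}. For general $\lambda$, translate these two maps. Corollary \ref{cor:commute}(2) gives (1). It gives the same formula for the cone of $u'_j$, with the two factors exchanged. In both cases the factor indexed by $[j+1,s]$ has degree $p_j(\lambda)+1$. An Eisenstein series has zero stalks outside the image of the relevant component of $\Bun_P$. This proves (2) and (3).
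\end{proof}

For $d\in\Z$, let $\lambda^d$ be the element of degree $d$ such that $p_j(\lambda^d)=\lfloor d(s-j)/s\rfloor$ for all $j$. Note that $\lambda^0=0$.

\begin{prop}\label{prop:window}
The sheaf $X_{\lambda^d}$ has zero stalk at every unstable bundle.
\end{prop}

\begin{proof}
For $I\subset[1,s-1]$ put $\alpha_I=\sum_{j\in I}\alpha_j$. We first show that $X_{-\alpha_I}$ has no non-zero unstable stalk, by induction on $s$ and then on $|I|$. This is clear if $I$ is empty.

Otherwise let $j\in I$. By Lemma \ref{lem:maps}(1), the cone of $u_j:X_{-\alpha_I}\to X_{-\alpha_{I\setminus\{j\}}}$ is a shift of the Eisenstein series of
\[
T^{-\alpha_{I\cap[j+1,s-1]}}\,i_!\Sp([j+1,s])\ \boxtimes\ T^{-\alpha_{I\cap[1,j-1]}}\,T^{e_j-e_1}\,i_!\St([1,j]).
\]
By Proposition \ref{prop:vm}, $T^{e_j-e_1}i_!\St([1,j])$ is a shift of $i_!\Sp([1,j])$. By induction on $s$, both factors are therefore extended by zero from the trivial bundle. So is their Eisenstein series, and the claim follows.

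Now let $E$ be unstable of degree $d$, and let $\mathbf d=(d_a)$ be the degree of $\gr E$. By \eqref{eq:HN} and Corollary \ref{cor:commute}(3), it suffices to show that $\CT_JX_{\lambda^d}$ vanishes in degree $\mathbf d$, for each $J$ whose ranks are those of $\gr E$. For such a $J$ we have $d_1>d|J_1|/s$.

Put $I=\{j<s:j\in J_1,\ j+1\notin J_1\}$ and $\mu=\lambda^d+\alpha_I$. If $[a,b]$ is a maximal interval contained in $J_1$, then
\[
p_{a-1}(\mu)\le d(s-a+1)/s,\qquad p_b(\mu)\ge d(s-b)/s .
\]
Subtracting, and summing over these intervals, we get $\sum_{j\in J_1}\mu_j\le d|J_1|/s<d_1$. The trivial bundle has no subbundle of positive degree. Hence $\CT_JX_{-\alpha_I}$ vanishes in degree $\mathbf d-\deg_J\mu$. Since $X_{\lambda^d}$ is a shift of $T^\mu X_{-\alpha_I}$, Corollary \ref{cor:commute}(1) concludes the proof.
\end{proof}

\subsection{Construction of a periodic sheaf}

\begin{defi}
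Let $J$ be an ordered partition. A sheaf $\GC\in\DC_J$ on the component of degree zero is \emph{periodic} if $T^\mu\GC[\,|\mu|\,]\cong\GC$ whenever $\deg_J\mu=0$.
\end{defi}

Write $\mu\ge0$ if $\mu$ is a non-negative integral combination of the $\alpha_j$. By Lemma \ref{lem:maps}(2), for $\mu\ge0$,
\begin{equation}\label{eq:stab}
\text{every composite }X_{\lambda^d}\to X_{\lambda^d+\mu}\text{ of maps }u_j\text{ is an isomorphism at }E_d .
\end{equation}
Taking $d=0$, we get for all $\lambda$
\[
\Hom(X_\lambda,X_{\lambda+\mu})\cong\Hom(X_0,X_\mu)\cong\End_G(\Sp_0)=\Lambda .
\]
Every composite of maps $u_j$ is a non-zero element of this line.

Choose an increasing sequence $(\mu_m)$ of elements $\geq 0$ such that $p_j(\mu_m)\to\infty$ for all $1\le j<s$. Define
\[
\FC^0=\varinjlim_m X_{\mu_m}\in\DC_\phi .
\]
Any two such sequences can be interlaced, and the transition maps are unique up to non-zero scalars. So the isomorphism class of $\FC^0$ does not depend on the sequence. Translating the sequence shows that $\FC^0$ is periodic.

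Consequently the sheaf
\begin{equation}\label{eq:Fd}
\FC^d=T^\lambda\FC^0[\,|\lambda|\,]\qquad(\deg\lambda=d)
\end{equation}
depends only on $d$, up to isomorphism. Let $Y^d$ be its stalk at $E_d$. By \eqref{eq:stab} and Proposition \ref{prop:window},
\begin{equation}\label{eq:Yd}
i_!Y^d\cong X_{\lambda^d}.
\end{equation}
In particular $Y^0=\Sp_0$. For an interval $J$, we write $\FC^d(J)$ for the analogous sheaf on $\Bun_{g|J|}$.

\subsection{Statement of the main result}

\begin{theo}\label{th:main}
For every $d$ one has $\FC^d\cong\IC(\Sp_d)$.
\end{theo}

We argue by induction on $s$, for all $\pi$ at once. Until the end of this section, we assume the theorem for all intervals of length less than $s$. We treat the unstable stalks first, and then the semistable ones.

\subsection{Reduction to the semistable stalks}

Let $\GC\in\DC_J$ be periodic, let $J'$ be a refinement of $J$, and let $\GC'$ be the part of degree zero of $\CT_{J'}\GC$. By Corollary \ref{cor:commute}(1), $\GC'$ is periodic. Its stalk at the trivial bundle is the $\phi_{J'}$-part of the Jacquet module of the corresponding stalk of $\GC$.

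Let $\lambda\in\Z^s$, and let $\mathbf d'$ be a degree for $M_{J'}$ lying above $\deg_J\lambda$. Choose $\lambda'$ with $\deg_{J'}\lambda'=\mathbf d'$. Periodicity gives $T^\lambda\GC[\,|\lambda|\,]\cong T^{\lambda'}\GC[\,|\lambda'|\,]$. Hence
\begin{equation}\label{eq:move}
\text{the part of degree }\mathbf d'\text{ of }\CT_{J'}(T^\lambda\GC)\text{ is }T^{\lambda'}\GC'[\,|\lambda'-\lambda|\,].
\end{equation}

\begin{lem}\label{lem:zero}
A periodic sheaf whose stalk at the trivial bundle is zero is itself zero.
\end{lem}

\begin{proof}
We use descending induction on the number of parts of $J$. For every proper refinement $J'$, the sheaf $\GC'$ is periodic and has zero stalk at the trivial bundle, so it is zero. By \eqref{eq:HN}, Corollary \ref{cor:commute}(3) and \eqref{eq:move}, all the unstable stalks of $\GC$ vanish.
\end{proof}

Suppose now that the parts of $J$ are intervals, in any order. Put
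\[
\FC_J^{\mathbf d}=\boxtimes_a\FC^{d_a}(J_a),\qquad|\lambda|_J=\sum_a\sum_{j\in J_a}(2j-\min J_a-\max J_a)\lambda_j .
\]
Then $\FC_J^{\deg_J\lambda}=T^\lambda\FC_J^0[\,|\lambda|_J]$. Also $|\mu|_J=|\mu|$ when $\deg_J\mu=0$, so $\FC_J^0$ is periodic. Call a refinement \emph{standard} if it cuts each $J_a$ into intervals listed in decreasing order. There is at most one standard refinement with given ranks.

\begin{prop}\label{prop:unique}
Let $\GC\in\DC_J$ be periodic, with stalk $\boxtimes_a\Sp(J_a)$ at the trivial bundle.
\begin{enumerate}
\item Let $E$ be unstable of degree $\deg_J\lambda$, and let $\mathbf d'$ be the degree of $\gr E$. The stalk of $T^\lambda\GC[\,|\lambda|_J]$ at $E$ is zero unless the ranks of $\gr E$ are those of a standard refinement $J'$. In that case it is, up to an unramified character,
\begin{equation}\label{eq:final}
\boxtimes_b\Sp_{d'_b}(J'_b)\,[\,c(E)/g-c(E)\,].
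\end{equation}
\item One has $\GC\cong\IC(\boxtimes_a\Sp(J_a))\cong\FC_J^0$.
\end{enumerate}
\end{prop}

\begin{proof}
We use descending induction on the number of parts of $J$, for $\pi$ and $\pi^\vee$ together. Let $J'$ be a proper refinement. The Jacquet module of $\Sp(J_a)$ contains only the decreasing ordering. So if $J'$ is not standard, then $\GC'=0$ by Lemma \ref{lem:zero}.

If $J'$ is standard, then $\GC'\cong\FC^0_{J'}$ by induction. Formula \eqref{eq:move} shows that the part of degree $\mathbf d'$ of $\CT_{J'}(T^\lambda\GC[\,|\lambda|_J])$ is
\begin{equation}\label{eq:CTF}
\FC_{J'}^{\mathbf d'}[\kappa],\qquad\kappa=|\lambda'|_J-|\lambda'|_{J'} .
\end{equation}

Let us compute $\kappa$. Suppose that $J_a$ is cut into intervals $J'_1>\dots>J'_t$, of lengths $s_b$. Then
\[
(\min J'_b+\max J'_b)-(\min J_a+\max J_a)=\sum_{b'>b}s_{b'}-\sum_{b'<b}s_{b'} .
\]
So $J_a$ contributes $\sum_{b<b'}(d'_bs_{b'}-d'_{b'}s_b)$ to $\kappa$. When $\mathbf d'$ is the degree of $\gr E$, this gives $\kappa=c(E)/g$.

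The parts of $J'$ have length less than $s$. The semistable stalk of $\FC_{J'}^{\mathbf d'}$ is therefore $\boxtimes_b\Sp_{d'_b}(J'_b)$. With \eqref{eq:HN} and Corollary \ref{cor:commute}(3), this proves (1).

In particular $\GC$ is admissible, and its unstable stalks lie in degrees $<c(E)$. By \eqref{eq:dual}, $\DD\GC$ satisfies the hypotheses of the proposition for the contragredient family, so (1) applies to it as well. Thus \eqref{eq:IC} holds, and $\GC$ is the intersection complex. This applies in particular to $\FC^0_J$, whence (2).
\end{proof}

Take for $J$ the partition with one part. We obtain $\DD\FC^0_\pi\cong\FC^0_{\pi^\vee}$, where the index records the supercuspidal representation. By \eqref{eq:dual} and \eqref{eq:Fd}, it follows that
\begin{equation}\label{eq:selfdual}
\DD\FC^d_\pi\cong\FC^d_{\pi^\vee}\qquad\text{for all }d .
\end{equation}
So $\FC^d$ is admissible and satisfies \eqref{eq:IC}. It remains to prove that $Y^d\cong\Sp_d$.

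\subsection{End of the proof of Theorem \ref{th:main}}

Since $|(g,\dots,g)|=0$, the sheaf $\FC^{d+n}$ is the translate of $\FC^d$ by $\OC(1)$. We may therefore assume $d\ge0$ and use induction on $d$, for all $\pi$ at once. The case $d=0$ is known.

Let $d\ge1$. By \eqref{eq:Yd}, the total cohomology of $Y^d$ has finite length. Its constituents have parameter $\phi$, so (R1) applies to them.

\medskip\noindent\emph{First case: $e=\gcd(s,d)>1$.} Decompose $E_d$ into $e$ isomorphic subbundles. By Corollary \ref{cor:commute}(3) and the proof of Proposition \ref{prop:unique}, the corresponding Jacquet module of $Y^d$ is the semistable stalk of \eqref{eq:CTF}. Here $J'$ is the standard refinement into $e$ intervals of equal length. The slopes are equal, so $\kappa=0$. The Jacquet module is thus $\boxtimes_b\Sp_{d/e}(J'_b)$, in degree zero. This Jacquet functor is exact and kills no constituent of $Y^d$. Hence $Y^d\cong\Sp_d$ by (R1).

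\medskip\noindent\emph{Second case: $\gcd(s,d)=1$.} By (R1), every constituent of $Y^d$ is $\Sp_d$. By \eqref{eq:Yd} and Lemma \ref{lem:brick},
\[
Y^d\cong\Sp_d[a(\pi)]
\]
for an integer $a(\pi)$. By \eqref{eq:selfdual}, $a(\pi^\vee)=-a(\pi)$. So it suffices to prove that $a(\pi)\le0$ for all $\pi$.

Put $e'=\gcd(s,d-1)$ and $\lambda=\lambda^{d-1}+e_1$. The induction hypothesis and \eqref{eq:Yd} give
\[
T_1(i_!\Sp_{d-1})\cong X_\lambda[s-1].
\]
We have $p_j(\lambda)=\lfloor(d-1)(s-j)/s\rfloor\le p_j(\lambda^d)$ for $1\le j<s$. Recall the identity
\[
\sum_{i=1}^{s-1}\lfloor di/s\rfloor=\tfrac12\bigl((d-1)(s-1)+\gcd(s,d)-1\bigr).
\]
It shows that one passes from $\lambda$ to $\lambda^d$ in $(s-e')/2$ steps of the form $\nu\mapsto\nu+\alpha_j$. At each step
\[
p_j(\nu)+1\le\lfloor d(s-j)/s\rfloor<d(s-j)/s ,
\]
the last inequality because $d$ is prime to $s$. The quotients of rank $(s-j)g$ of $E_d$ have degree at least $d(s-j)/s$. So $u'_j$ is an isomorphism at $E_d$ at each step, by Lemma \ref{lem:maps}(3). Hence $(X_\lambda)_{E_d}\cong Y^d[e'-s]$, and
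\[
(T_1i_!\Sp_{d-1})_{E_d}\cong\Sp_d[a(\pi)+e'-1].
\]
The left side is a direct summand of $(Ti_!\Sp_{d-1})_{E_d}$. By Lemma \ref{lem:artin} and (R2), it lies in degrees $\ge1-e'$. Therefore $a(\pi)\le0$. \qed

\section{Realization of the Arthur parameters}

\subsection{Proof of the theorems of the introduction}

\begin{proof}[Proof of Theorem \ref{thC}]
By Theorem \ref{th:main}, the components of $\FC$ are the $\FC^d$. Assertion (1) is then Proposition \ref{prop:unique}(1). By \eqref{eq:Fd} we have $T^\lambda\FC\cong\FC[-|\lambda|]$, so \eqref{eq:TV} gives
\[
T_V\FC\cong\bigoplus_\lambda\FC\otimes V_\lambda[-|\lambda|]=\bigoplus_i\FC\otimes V_i[-i].
\]
The action of $W$ is read off from \eqref{eq:univ}. Each $x_j$ acts on $\FC^d$ by a scalar, since $\End(\FC^d)=\Lambda$. This scalar is $1$, because $\FC^d\in\DC_\phi$. The monodromy operator sends the summand of index $i$ to that of index $i-2$, so it acts by zero on the perverse cohomology sheaves. Thus $W$ acts on them through $V\circ\phi$.
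\end{proof}

\begin{proof}[Proof of Theorems \ref{thA} and \ref{thB}]
By proper base change, the stalk of $T_{\wedge^a}\FC$ at $E_d$ is
\[
R\Gamma(\Gr_C,\beta^*\IC(\Sp_{d-a}))[N](N/2).
\]
By Theorem \ref{thC}, its cohomology in degree $i$ is $\Sp_d\otimes(\wedge^a\phi)_i$. This is Theorem \ref{thB}.

In the same way, the stalk of $T^\vee\FC$ at the trivial bundle is
\[
R\Gamma(\P^{n-1}_C,\beta^*\IC(\tau))[n-1](\tfrac{n-1}2).
\]
Its cohomology in degree $i=s+1-2j$ is $\Sp_0\otimes\sigma_j^\vee=\Sp_0\otimes\sigma^\vee(-i/2)$, for $1\le j\le s$. It is zero in the other degrees. Putting $m=n-1+i$ gives Theorem \ref{thA}.
\end{proof}

\subsection{The boundary of the Drinfeld tower}

Theorem \ref{thC}(1), applied to $\OC(1/h)\oplus\OC^{n-h}$, describes the middle extension along the rational subspaces.

\begin{coro}
Let $\Omega_h\subset\P^{n-1}$ be the Drinfeld space of a rational subspace of dimension $h<n$. The restriction of $\beta^*\IC(\tau)$ to $\Omega_h$ is zero unless $h=tg$ for an integer $t$. In that case it is concentrated in degree $(s-t)(g-1)$. Up to unramified twists, it is then $\LC_{\tau_t}\otimes\Sp_{s-t}(\pi)$, where $\tau_t$ is the transfer of $\St_t(\pi)$ to the division algebra of invariant $1/h$.
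\end{coro}

Consider finally the first covering, whose Galois group is $\F_{q^n}^*$. If $\tau$ has level zero and contains a character $\theta$ of this group, then $g$ is the number of conjugates of $\theta$ under Frobenius. The primitive characters are those with $s=1$. For them the boundary stalks vanish, and Theorem \ref{thA} gives back the supercuspidal representations found in \cite{Wa} and, in de Rham cohomology, in \cite{Jun}. Each non-primitive character gives a Speh representation of level zero, which occurs in exactly $s=n/g$ degrees.

\begin{thebibliography}{BZSV}
\small
\bibitem[ALB]{ALB} J. Ansch\"utz, A.-C. Le Bras, \emph{Averaging functors in Fargues' program for $\GL_n$}, arXiv:2104.04701.
\bibitem[Bad]{Bad} A. I. Badulescu, \emph{Jacquet--Langlands et unitarisabilit\'e}, J. Inst. Math. Jussieu 6 (2007).
\bibitem[BM]{BM} B. Bhatt, A. Mathew, \emph{The arc-topology}, Duke Math. J. 170 (2021).
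\bibitem[Boy]{Boy} P. Boyer, \emph{Monodromie du faisceau pervers des cycles \'evanescents de quelques vari\'et\'es de Shimura simples}, Invent. Math. 177 (2009).
\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.
\bibitem[CDN]{CDN} P. Colmez, G. Dospinescu, W. Nizio\l, \emph{Cohomologie $p$-adique de la tour de Drinfeld: le cas de la dimension 1}, J. Amer. Math. Soc. 33 (2020).
\bibitem[Dat1]{Dat1} J.-F. Dat, \emph{Th\'eorie de Lubin--Tate non-ab\'elienne et repr\'esentations elliptiques}, Invent. Math. 169 (2007).
\bibitem[Dat2]{Dat2} J.-F. Dat, \emph{Op\'erateur de Lefschetz sur les tours de Drinfeld et Lubin--Tate}, Compos. Math. 148 (2012).
\bibitem[DKV]{DKV} P. Deligne, D. Kazhdan, M.-F. Vign\'eras, \emph{Repr\'esentations des alg\`ebres centrales simples $p$-adiques}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
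\bibitem[DN]{DN} G. Dospinescu, W. Nizio\l, \emph{On the de Rham flip-flopping in dual towers}, arXiv:2603.07869.
\bibitem[Dr]{Dr} V. G. Drinfeld, \emph{Coverings of $p$-adic symmetric regions}, Funct. Anal. Appl. 10 (1976).
\bibitem[FLN]{FLN} E. Frenkel, R. Langlands, B. C. Ng\^o, \emph{Formule des traces et fonctorialit\'e: le d\'ebut d'un programme}, Ann. Sci. Math. Qu\'ebec 34 (2010).
\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[Han1]{Han1} D. Hansen, \emph{On the supercuspidal cohomology of basic local Shimura varieties}, preprint.
\bibitem[Han2]{Han2} D. Hansen, \emph{Beijing notes on the categorical local Langlands conjecture}, arXiv:2310.04533.
\bibitem[Har]{Har} M. Harris, \emph{Supercuspidal representations in the cohomology of Drinfel'd upper half spaces; elaboration of Carayol's program}, Invent. Math. 129 (1997).
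\bibitem[HHS]{HHS} L. Hamann, D. Hansen, P. Scholze, \emph{Geometric Eisenstein series I: finiteness theorems}, arXiv:2409.07363.
\bibitem[HI]{HI} L. Hamann, N. Imai, \emph{Dualizing complexes on the moduli of parabolic bundles}, arXiv:2401.06342.
\bibitem[HKW]{HKW} D. Hansen, T. Kaletha, J. Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).
\bibitem[HT]{HT} M. Harris, R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.
\bibitem[Jun]{Jun} D. Junger, \emph{Cohomologie de de Rham du rev\^etement mod\'er\'e de l'espace de Drinfeld}, arXiv preprint, 2022.
\bibitem[Ngu]{Ngu} K. H. Nguyen, \emph{On categorical local Langlands program for $\GL_n$}, arXiv preprint, 2023.
\bibitem[OS]{OS} E. Opdam, M. Solleveld, \emph{Homological algebra for affine Hecke algebras}, Adv. Math. 220 (2009).
\bibitem[Sch]{Sch} P. Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.
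\bibitem[SS]{SS} V. S\'echerre, S. Stevens, \emph{Smooth representations of $\GL_m(D)$ VI: semisimple types}, Int. Math. Res. Not. (2012).
\bibitem[Wa]{Wa} H. Wang, \emph{L'espace sym\'etrique de Drinfeld et correspondance de Langlands locale I}, Math. Z. 278 (2014).
\bibitem[Zel]{Zel} A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).
\end{thebibliography}

\end{document}
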